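\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}

\begin{document}

\title{Unsolvable problems for aspherical 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the homeomorphism problem for closed aspherical 4-manifolds is unsolvable, already for genus 2 surface bundles over a fixed surface. We also show that no algorithm decides whether a surface bundle over a surface has a section. It follows that there is a surface bundle with a profinite section but no continuous one.
\end{abstract}

\maketitle

\section{Introduction}

Markov [Mar] proved that, for some $k$, no algorithm can recognize $\#_k(S^2\times S^2)$ among closed 4-manifolds. Gordon [G] obtained $k=12$, Tancer [T] $k=9$, and Kegel, Li and Ren [KLR] $k=7$. Each of these proofs starts from an {\it Adjan-Rabin set}, a recursively enumerable set of finite presentations for which triviality of the presented group is undecidable, and realizes these groups as fundamental groups. The manifolds that arise are not aspherical, and their groups typically have unsolvable word problem.

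One might hope that the difficulty disappears for aspherical manifolds with well-behaved fundamental groups. We show that it does not. Let $\Sigma_g$ denote the closed orientable surface of genus $g$. A surface bundle will be specified by its monodromy, written in terms of Dehn twists; a triangulation can be computed from this.

\begin{theorem}\label{homeo}
There is a $\Sigma_2$-bundle $M$ over $\Sigma_{16}$ such that no algorithm decides whether a given $\Sigma_2$-bundle $M'$ over $\Sigma_{16}$ is homeomorphic to $M$. The same holds for diffeomorphism, for homotopy equivalence, and for the existence of a common finite cover. All four problems remain unsolvable if the algorithm need only work when $\pi_1(M')$ and $\pi_1(M)$ have isomorphic profinite completions.
\end{theorem}

The manifolds in the proof are aspherical and symplectic. Their fundamental groups are semidirect products of two surface groups, so they are residually finite and have uniformly solvable word problem. In particular, the isomorphism problem is unsolvable for residually finite Poincar\'e duality groups of dimension 4. By contrast, it is solvable for fundamental groups of closed negatively curved manifolds [S].

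\begin{corollary}\label{dims}
The homeomorphism problem for closed orientable aspherical $n$-manifolds is solvable if and only if $n\le 3$.
\end{corollary}

Our second theorem concerns the existence of sections, the topological counterpart of the existence of rational points on a curve. Bundles without sections are known to exist; see [H], [LLSS].

\begin{theorem}\label{sect}
There are integers $g,h\ge 2$ such that no algorithm decides whether a given $\Sigma_h$-bundle over $\Sigma_g$ has a continuous section.
\end{theorem}

By analogy with Grothendieck's section conjecture, Li, Litt, Salter and Srinivasan [LLSS] asked whether a surface bundle $E\to B$ must have a section if the map of profinite completions $\widehat{\pi_1(E)}\to\widehat{\pi_1(B)}$ splits. The answer is no.

\begin{corollary}\label{prof}
There is a surface bundle $E\to B$, with closed fibre and base of genus at least $2$, that has no continuous section although $\widehat{\pi_1(E)}\to\widehat{\pi_1(B)}$ has a continuous splitting.
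\end{corollary}

In both proofs the Adjan-Rabin group, or the group with unsolvable word problem, is placed in the monodromy by means of Mihailova's subgroups of a product of two free groups [Mih]. Miller [Mil] used these subgroups to prove that the generation problem is unsolvable. The closest earlier work on Theorem \ref{homeo} that we know of is that of Zimmermann [Z] and Levitt [L], who use them as monodromy groups for extensions of $\Z^4$; the corresponding torus bundles over surfaces have dimension 6. The profinite density of such subgroups was exploited by Platonov and Tavgen [PT] and Bridson [B]. For Theorem \ref{sect} we need an obstruction to sections that is invisible in finite quotients, and we obtain one from the Milnor-Wood inequality.

We do not address the recognition problem for $S^4$, which is Question 1.2 of [G]. For aspherical manifolds the natural next question is the following.

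\begin{question}
Is the homeomorphism problem solvable for closed 4-manifolds of nonpositive sectional curvature?
\end{question}

Section 2 contains the group theory. Theorem \ref{homeo} is proved in Section 3, and Theorem \ref{sect} in Section 4.

\section{The Algebra}

We write $[a,b]=aba^{-1}b^{-1}$. Let $P=(x_1,\dots,x_n:r_1,\dots,r_k)$ present a group $G_P$, let $\Phi$ be the free group on $x_1,\dots,x_n$, and put
$$H_P=\{(u,v)\in\Phi\times\Phi : u=v \text{ in } G_P\}.$$
Since $(u,v)=(uv^{-1},1)(v,v)$, this group is generated by the entries of the $(n+k+1)$-tuple
$$T_P=\big((x_1,x_1),\dots,(x_n,x_n),(r_1,1),\dots,(r_k,1),(1,1)\big).$$
We will use Grunewald's theorem [Gr]: if $G_P$ is infinite and $\Phi\to G_P$ is not injective, then $H_P$ is not finitely presentable.

Regard a $d$-tuple in a group as a homomorphism from the free group of rank $d$. Two tuples are {\it Nielsen equivalent} if they differ by an automorphism of that free group. For example, we may permute or invert entries, or multiply one entry by any element of the subgroup generated by the others.

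The trivial entry of $T_P$ plays the role of Markov's extra 2-handles. That one such entry is enough in the next lemma is an adaptation of [G, Lemma 3.2]. For $n=2$ let $T_0$ be the $(k+3)$-tuple
$$T_0=\big((x_1,x_1),(x_2,x_2),(x_2,1),(1,1),\dots,(1,1),(x_1,1)\big),$$
whose entries generate $\Phi\times\Phi$.

\begin{lemma}\label{nielsen}
Suppose that $n=2$ and $G_P$ is perfect. Let $\Delta$ be a quotient of $\Phi$ that is normally generated by $r_1,\dots,r_k$. Then the images of $T_P$ and $T_0$ in $\Delta\times\Delta$ are Nielsen equivalent.
\end{lemma}

\begin{proof}
The first $k+2$ entries of $T_P$ generate $\Delta\times\Delta$, so we may change the last entry to $(x_1,1)$. This entry and the first two generate a subgroup containing $\langle\!\langle x_1\rangle\!\rangle\times 1$. We may therefore replace each $(r_j,1)$ by $(x_2^{e_j},1)$, where $e_j$ is the exponent sum of $x_2$ in $r_j$. As $G_P$ is perfect, $\gcd(e_1,\dots,e_k)=1$. The Euclidean algorithm now converts these $k$ entries to $(x_2,1),(1,1),\dots,(1,1)$.
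\end{proof}

By a {\it surface group} we mean $\pi_1(\Sigma_g)$ with $g\ge2$. In a surface group, roots are unique, a nontrivial finitely generated normal subgroup has finite index, and two nontrivial normal subgroups cannot centralize each other.

If $N$ is a normal subgroup of $\Gamma$, with centralizer $C$, we call $\Gamma/NC\subset\mathrm{Out}(N)$ the {\it monodromy group} of $(\Gamma,N)$. The next lemma is due to Johnson [J]; we include the short proof.

\begin{lemma}\label{unique}
Let $N,N'$ be normal subgroups of $\Gamma$ such that $N$, $N'$, $\Gamma/N$ and $\Gamma/N'$ are surface groups. If the centralizer $C$ of $N$ is nontrivial and the monodromy group of $(\Gamma,N)$ is infinite, then $N=N'$.
\end{lemma}

\begin{proof}
The image of $N'$ in $\Gamma/N$ is either trivial or of finite index. In the first case $N/N'$ is a finitely generated normal subgroup of infinite index in $\Gamma/N'$, so $N=N'$.

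In the second case, note that $C$ injects into $\Gamma/N$. The images of $N'$ and $C$ there are nontrivial normal subgroups, so $1\ne[N',C]\subset N'\cap C$. The normal subgroups $N'\cap C$ and $N'\cap N$ of $N'$ centralize each other, so $N'\cap N=1$. But then $N'\subset C$, and the monodromy group is finite, contrary to hypothesis.
\end{proof}

The remaining lemma is for use in Section 4. Let $z:\R\to\R$ be the translation $z(t)=t+1$, and let $\HH$ be the group of homeomorphisms of $\R$ that commute with $z$. Part (a) below is a weak form of the Milnor-Wood inequality [Miln], [W], and the proof of (b) uses Anderson's commutator trick [A].

\begin{lemma}\label{circle}
{\rm (a)} If $d\geq 1$ and $|m|\ge 2d$, then $z^m$ is not a product of $d$ commutators in $\HH$.

{\rm (b)} Let $w\in\HH$ be nontrivial and fix $\Z$ pointwise. Then there are $f_i,g_i,h_i\in\HH$, $1\le i\le4$, such that
$$\prod_{i=1}^4 h_i\,[\,f_i\,wf_i^{-1}w^{-1},\,g_i\,]\,h_i^{-1}=z.$$
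\end{lemma}

\begin{proof}
(a) For $\alpha\in\HH$, any two values of the function $\alpha(t)-t$ differ by less than 1. Hence a commutator moves every point by less than 2, and a product of $d$ commutators moves every point by less than $2d$.

(b) Call an element of $\HH$ {\it local} if it fixes some open interval pointwise. Let $\sigma$ be translation by $1/2$. Choose $\ell\in\HH$ that agrees with $\sigma$ on $[0,0.1]$ and is the identity on $[0.7,0.9]$. Then $\ell$ and $\sigma\ell^{-1}$ are local, so $z=\sigma^2$ is a product of four local elements. It therefore suffices to write an arbitrary local element $\ell$ as $h[fwf^{-1}w^{-1},g]h^{-1}$.

Choose an open interval $I\subset(0,1)$ disjoint from $w(I)$. There is $h\in\HH$ such that $\ell_0=h^{-1}\ell h$ is supported in $J+\Z$, for some compact interval $J\subset I$. Choose $g\in\HH$, supported in $I+\Z$, such that the intervals $g^j(J)$, $j\ge0$, are disjoint and converge to a point of $I$. Then $f=\prod_{j\ge0}g^j\ell_0g^{-j}$ is an element of $\HH$ supported in $I+\Z$, and $[f,g]=\ell_0$. Finally, $wf^{-1}w^{-1}$ is supported in $w(I)+\Z$, so it commutes with $f$ and $g$. Thus $[fwf^{-1}w^{-1},g]=\ell_0$.
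\end{proof}

\section{The Topology}

We use the following standard fact. It holds because the elementary Nielsen automorphisms are realized by sliding, flipping and interchanging handles.

\smallskip
\noindent $(*)$ \ {\it Let $U$ be an orientable 3-dimensional handlebody, with base point in a disk $D\subset\partial U$. Every automorphism of $\pi_1(U)$ is induced by a diffeomorphism of $U$ that is the identity near $D$.}
\smallskip

Let $U$ have genus $d\ge2$, and put $B=\partial U$. Write
$$S=\pi_1(B)=\Big\langle a_1,b_1,\dots,a_d,b_d:\prod[a_i,b_i]\Big\rangle,$$
where the $b_i$ bound disks in $U$ and the $a_i$ form a basis of $\pi_1(U)$.

Let $\Sigma$ be a closed orientable surface with base point, and put $\Pi=\pi_1(\Sigma)$. Let $T=(\mu_1,\dots,\mu_d)$ be a tuple of orientation-preserving diffeomorphisms of $\Sigma$ that fix the base point. Define $\rho_T:S\to\mathrm{Diff}(\Sigma)$ by $\rho_T(a_i)=\mu_i$ and $\rho_T(b_i)=1$. Let $M(T)$ be the flat $\Sigma$-bundle over $B$ with holonomy $\rho_T$. Then
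$$\pi_1(M(T))=\Pi\rtimes_{\rho_T}S.$$
If $T$ and $T'$ are Nielsen equivalent, then by $(*)$ there is a diffeomorphism $\varphi$ of $B$ with $\rho_{T'}=\rho_T\circ\varphi_*$. Hence $M(T')$ is diffeomorphic to $M(T)$.

For the rest of this section let $\Sigma=\Sigma_2$, and let $\Phi$ be free on $x_1,x_2$. Choose two disjoint one-holed tori in $\Sigma$ that miss the base point. Let $\Phi$ act on each of them, with $x_1$ and $x_2$ acting as the squares of Dehn twists about two curves that meet once. The corresponding matrices
$$\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-2&1\end{pmatrix}$$
generate a free group of rank 2. So we obtain an action of $\Phi\times\Phi$ on $\Sigma$ that is faithful on $H_1(\Sigma)$. We may take the twists to preserve area, and then $M(T)$ is symplectic for every tuple $T$ in $\Phi\times\Phi$.

By [G, Theorem 2.2 and the proof of Lemma 2.1], there is an Adjan-Rabin set $\mathcal P$ of presentations with 2 generators and 13 relators, such that each $G_P$, $P\in\mathcal P$, is either trivial or contains a group with unsolvable word problem. For $P\in\mathcal P$ put
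$$M_P=M(T_P),\qquad M=M(T_0).$$
These are $\Sigma_2$-bundles over $\Sigma_{16}$, and $M_P$ can be computed from $P$.

\begin{lemma}\label{main}
Let $P\in\mathcal P$.

{\rm (a)} If $G_P=1$, then $M_P$ is diffeomorphic to $M$.

{\rm (b)} If $G_P\ne1$, then no finite index subgroup of $\pi_1(M_P)$ is isomorphic to a finite index subgroup of $\pi_1(M)$.

{\rm (c)} If $G_P$ has no nontrivial finite quotient, then $\pi_1(M_P)$ and $\pi_1(M)$ have isomorphic profinite completions.
\end{lemma}

\begin{proof}
(a) This is Lemma \ref{nielsen} with $\Delta=\Phi$.

(b) Let $T$ be $T_P$ or $T_0$, and let $H\subset\Phi\times\Phi$ be the infinite group generated by its entries. Let $\Gamma$ have finite index in $\Pi\rtimes_{\rho_T}S$, and put $N=\Gamma\cap\Pi$. Then $N$ and $\Gamma/N$ are surface groups.

Since $H$ acts faithfully on $H_1(\Sigma)$, the centralizer of $\Pi$ in $\Pi\rtimes S$ is $\ker\rho_T\subset S$. By uniqueness of roots, an automorphism of $\Pi$ that is the identity on $N$ is the identity. Hence the centralizer of $N$ in $\Gamma$ is $C=\Gamma\cap\ker\rho_T$. It is nontrivial, because it contains a nonzero power of $b_1$.

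Now $\Gamma/C$ has finite index in $\Pi\rtimes H$, and $N$ has finite index in $\Pi$. So the monodromy group $\Gamma/NC$ maps onto a finite index subgroup of $H$, with finite kernel. In particular it is infinite, and it is finitely presentable if and only if $H$ is. By Lemma \ref{unique}, $N$ is determined by the abstract group $\Gamma$, and hence so is the monodromy group.

For $T=T_0$ we have $H=\Phi\times\Phi$, which is finitely presentable. For $T=T_P$ with $G_P\neq1$, the group $G_P$ is infinite and not free, so $H=H_P$ is not finitely presentable by Grunewald's theorem. This proves (b).

(c) Let $K$ be a characteristic subgroup of finite index in $\Pi$. The action of $\Phi\times\Phi$ on $\Pi/K$ factors through $\Delta\times\Delta$, for some finite quotient $\Delta$ of $\Phi$. By hypothesis, $G_P$ is perfect and its relators normally generate $\Delta$. So by Lemma \ref{nielsen}, $T_P$ is Nielsen equivalent to a tuple $T'$ that has the same image as $T_0$ in $\Delta\times\Delta$. Therefore
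$$\pi_1(M_P)/K\;\cong\;(\Pi/K)\rtimes_{\rho_{T'}}S\;=\;(\Pi/K)\rtimes_{\rho_{T_0}}S\;=\;\pi_1(M)/K.$$
Every homomorphism from $\pi_1(M_P)$ or $\pi_1(M)$ to a finite group kills some such $K$. Thus the two groups have the same finite quotients. For finitely generated groups this implies that the profinite completions are isomorphic [DFPR].
\end{proof}

\begin{proof}[Proof of Theorem \ref{homeo}]
By Lemma \ref{main}(a) and (b), each of the four relations in the theorem holds between $M_P$ and $M$ if and only if $G_P=1$. Suppose that some algorithm decides one of them whenever the profinite completions are isomorphic. Given $P\in\mathcal P$, run three processes in parallel:

(i) search for a derivation of $x_1=x_2=1$ from the relators;

(ii) search for a nontrivial finite quotient of $G_P$;

(iii) run the algorithm on $M_P$, and wait for the answer ``no''.

\noindent If $G_P=1$, then (i) succeeds and the other two do not. If $G_P\neq1$, then (i) does not succeed, but by Lemma \ref{main}(c) at least one of (ii) and (iii) does. This decides whether $G_P=1$, a contradiction.
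\end{proof}

If $\mathcal P$ is replaced by the 2-generator, 10-relator Adjan-Rabin set of [KLR], which comes from the same construction, then the genus of the base drops from 16 to 13.

\begin{proof}[Proof of Corollary \ref{dims}]
The problem is solvable for $n\le3$; see [K] for $n=3$. For $n\ge4$ consider the manifolds $M_P\times (S^1)^{n-4}$. Since $\pi_1(M_P)$ has trivial center, it is the quotient of $\pi_1(M_P\times (S^1)^{n-4})$ by its center, and likewise for $M$. So $M_P\times (S^1)^{n-4}$ is homeomorphic to $M\times (S^1)^{n-4}$ if and only if $G_P=1$.
\end{proof}

\section{Sections}

Bludov and Glass [BG] showed that there is a finitely presented right-orderable group $Q$ with unsolvable word problem. Being countable and right-orderable, $Q$ acts faithfully on $[0,1]$ by orientation-preserving homeomorphisms. We extend the action periodically, and so regard $Q$ as a subgroup of $\HH$ that fixes $\Z$ pointwise.

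Let $P$ be a finite presentation of $Q$ with twelve further generators $f_i,g_i,h_i$, $1\le i\le4$, and no further relators. Thus $G_P$ is the free product of $Q$ and a free group of rank 12. Let $P$ have $n$ generators and $k$ relators, and let $\Phi$, $H_P$ and $T_P$ be as in Section 2. Put $d=n+k+3$.

We first construct the fibre and the monodromy. Let $V$ be a handlebody obtained from a 3-ball by attaching, along three disjoint disks, two handlebodies $V',V''$ of genus $n$ and a solid torus. Take the base point on the free part of the boundary of the ball. Then
$$\pi_1(V)=\Phi'*\Phi''*\langle s\rangle,$$
where $\Phi'$ and $\Phi''$ are copies of $\Phi$. For $x\in\Phi$ we write $x',x''$ for its two copies.

By $(*)$, conjugation by each generator of $\Phi'$ is induced by a diffeomorphism of $V'$ that is the identity near the attaching disk, and similarly for $V''$. This gives an action of $\Phi\times\Phi$ on $V$. On $\pi_1(V)$, the element $(u,v)$ conjugates $\Phi'$ by $u'$, conjugates $\Phi''$ by $v''$, and fixes $s$.

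Let
$$W=\prod_{i=1}^4h_i''\,[\,f_i''(f_i')^{-1},\,g_i''\,]\,(h_i'')^{-1}\in\Phi'*\Phi''.$$
Using $(*)$ again, choose a diffeomorphism $\tau$ of $V$, equal to the identity near the base point, that induces the identity on $\Phi'*\Phi''$ and sends $s$ to $sW^{2d}$.

Now let $w$ be a word in the generators of $Q$. Put
$$\omega=(w,1)\in\Phi\times\Phi,\qquad\tau_w=\omega\tau\omega^{-1}.$$
Then $\tau_w$ induces the identity on $\Phi'*\Phi''$ and sends $s$ to $s\,\omega(W)^{2d}$. Restrict all these diffeomorphisms to $\Sigma=\partial V$, and form the $d$-tuple
$$T_w=(\mu_1,\dots,\mu_d)=(T_P,\tau,\tau_w).$$
Thus $\mu_1,\dots,\mu_{d-3}$ generate $H_P$, and $\mu_{d-2}=1$.

The bundle $M(T_w)$ has a section given by the base point, so we pass to a double cover. Let $e:\Pi\to\pi_1(V)\to\Z$ be the exponent sum of $s$. It is surjective and is preserved by every $\mu_i$. We may therefore define $\varepsilon:\Pi\rtimes S\to\Z/2$ by
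$$\varepsilon|_\Pi=e\bmod2,\qquad\varepsilon(b_{d-1})=\varepsilon(b_d)=1,$$
with $\varepsilon=0$ on the other generators of $S$. Let $E_w$ be the corresponding double cover of $M(T_w)$. It is a bundle over $B=\Sigma_d$ whose fibre is a connected double cover of $\Sigma$. The fibre and base do not depend on $w$, and $E_w$ can be computed from $w$.

\begin{lemma}\label{key}
The bundle $E_w\to B$ has a continuous section if and only if $w=1$ in $Q$.
\end{lemma}

\begin{proof}
Since $B$ is 2-dimensional, there is a section if and only if $\pi_1(E_w)\to S$ splits. A splitting is a homomorphism $S\to\ker\varepsilon\subset\Pi\rtimes S$ of the form
$$a_i\mapsto p_ia_i,\quad b_i\mapsto q_ib_i,\qquad p_i,q_i\in\Pi.$$
The $b_i$ and their conjugates centralize $\Pi$. So this assignment respects the relation of $S$ if and only if
\begin{equation}\label{eq}
\prod_{i=1}^d p_i\,\mu_i(q_i)\,p_i^{-1}q_i^{-1}=1\quad\text{in }\Pi.
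\end{equation}
Its image lies in $\ker\varepsilon$ if and only if
\begin{equation}\label{par}
e(q_{d-1}),\ e(q_d)\text{ are odd, and all other }e(p_i),\ e(q_i)\text{ are even.}
\end{equation}

Suppose first that $w=1$ in $Q$. Then $\omega\in H_P$, so $T_P$ is Nielsen equivalent to the tuple obtained by changing its last entry from $1$ to $\omega$. By $(*)$, this equivalence is realized by a diffeomorphism of $U$ supported in the sub-handlebody formed by the first $d-2$ handles. The induced automorphism of $S$ fixes $a_i$ and $b_i$ for $i\ge d-1$. It also preserves the subgroup generated by the remaining $a_i$ and $b_i$, on which $\varepsilon$ vanishes. Hence it preserves $\varepsilon|_S$, and we may assume that $\mu_{d-2}=\omega$.

Choose $y\in\Pi$ with $e(y)=1$, and put $c=\tau(y)y^{-1}$, so that $e(c)=0$. Set
$$q_{d-2}=c,\qquad q_{d-1}=y,\qquad q_d=\omega(y)^{-1},\qquad p_d=\omega(c)^{-1},$$
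and let all other $p_i,q_i$ be trivial. Then \eqref{par} holds. The factors of \eqref{eq} with $i=d-2$ and $i=d-1$ are $\omega(c)c^{-1}$ and $c$. Since $\tau_w(q_d)=\omega(\tau(y))^{-1}$, the last factor is the image under $\omega$ of
$$c^{-1}\,\tau(y)^{-1}\,c\,y=c^{-1}.$$
The product is $\omega(c)c^{-1}\cdot c\cdot\omega(c)^{-1}=1$, so $E_w$ has a section.

Now suppose that $w\ne1$ in $Q$. Extend the inclusion $Q\subset\HH$ to a homomorphism $\theta_0:G_P\to\HH$, by sending $f_i,g_i,h_i$ to the elements given by Lemma \ref{circle}(b). Define $\theta:\pi_1(V)\to\HH$ by
$$\theta(x')=\theta(x'')=\theta_0(x)\quad(x\in\Phi),\qquad\theta(s)=1.$$
Then $\theta(W)=1$, while $\theta(\omega(W))=z$ by the choice of $\theta_0$. For all $q\in\pi_1(V)$ we have
\begin{align*}
\theta(\mu(q))&=\theta_0(u)\,\theta(q)\,\theta_0(u)^{-1}\quad\text{for }\mu=(u,v)\in H_P,\\
\theta(\tau(q))&=\theta(q),\\
\theta(\tau_w(q))&=\theta(q)\,z^{2d\,e(q)}.
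\end{align*}
Indeed, in each line both sides are homomorphisms in $q$ (in the last line because $z$ is central), and they agree on $\Phi'$, $\Phi''$ and $s$. In the first line this uses $\theta_0(u)=\theta_0(v)$.

Suppose that \eqref{eq} and \eqref{par} have a solution, and apply the composite $\Pi\to\pi_1(V)\to\HH$, also denoted $\theta$, to \eqref{eq}. For $i\le d-2$, with $\mu_i=(u_i,v_i)$, the $i$th factor becomes the commutator $[\theta(p_i)\theta_0(u_i),\theta(q_i)]$. For $i=d-1$ it becomes $[\theta(p_i),\theta(q_i)]$, and for $i=d$ it becomes $[\theta(p_d),\theta(q_d)]\,z^{2d\,e(q_d)}$. Hence $z^{-2d\,e(q_d)}$ is a product of $d$ commutators in $\HH$. As $e(q_d)$ is odd, this contradicts Lemma \ref{circle}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sect}]
By Lemma \ref{key}, an algorithm for the existence of sections would solve the word problem in $Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{prof}]
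Let $E\to B$ be one of the bundles $E_w$, with group $\Gamma$ and fibre subgroup $N$. The map $\widehat\Gamma\to\widehat S$ has a continuous splitting if and only if the generators $a_i,b_i$ have lifts to $\widehat\Gamma$ that satisfy the relation of $S$. By compactness, this holds if and only if, for every finite quotient $\overline\Gamma$ of $\Gamma$, the homomorphism $S\to\overline\Gamma/\overline N$ lifts to $\overline\Gamma$. Here $\overline N$ is the image of $N$. So if there is no profinite splitting, a search through the finite quotients of $\Gamma$ will discover this.

On the other hand, if $E$ has a section, then a search for a solution of \eqref{eq} and \eqref{par} will find one. If every $E_w$ with a profinite splitting had a section, then exactly one of the two searches would terminate for each $w$. This would decide whether $E_w$ has a section, which by Lemma \ref{key} is impossible.
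\end{proof}

\begin{thebibliography}{DFPR}

\bibitem[A]{A} R. D. Anderson, The algebraic simplicity of certain groups of homeomorphisms, Amer. J. Math. 80 (1958), 955--963.

\bibitem[BG]{BG} V. V. Bludov and A. M. W. Glass, Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup, Proc. London Math. Soc. 99 (2009), 585--608.

\bibitem[B]{B} M. R. Bridson, Decision problems and profinite completions of groups, J. Algebra 326 (2011), 59--73.

\bibitem[DFPR]{DFPR} J. D. Dixon, E. W. Formanek, J. C. Poland and L. Ribes, Profinite completions and isomorphic finite quotients, J. Pure Appl. Algebra 23 (1982), 227--231.

\bibitem[G]{G} C. McA. Gordon, On the homeomorphism problem for 4-manifolds, New Zealand J. Math. 52 (2021--2022), 821--826.

\bibitem[Gr]{Gr} F. J. Grunewald, On some groups which cannot be finitely presented, J. London Math. Soc. 17 (1978), 427--436.

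\bibitem[H]{H} J. A. Hillman, Sections of surface bundles, Geom. Topol. Monogr. 19 (2015), 1--19.

\bibitem[J]{J} F. E. A. Johnson, A group theoretic analogue of the Parshin-Arakelov rigidity theorem, Arch. Math. 63 (1994), 354--361.

\bibitem[KLR]{KLR} M. Kegel, S. Y. Li and Q. Ren, Small undecidable groups and unrecognizable 4-manifolds, arXiv:2609.10461.

\bibitem[K]{K} G. Kuperberg, Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization, Pacific J. Math. 301 (2019), 189--241.

\bibitem[L]{L} G. Levitt, Unsolvability of the isomorphism problem for [free abelian]-by-free groups, preprint, 2008.

\bibitem[LLSS]{LLSS} W. Li, D. Litt, N. Salter and P. Srinivasan, Surface bundles and the section conjecture, Math. Ann. 386 (2023), 877--942.

\bibitem[Mar]{Mar} A. A. Markov, The insolubility of the problem of homeomorphy, Dokl. Akad. Nauk SSSR 121 (1958), 218--220.

\bibitem[Mih]{Mih} K. A. Mihailova, The occurrence problem for direct products of groups, Dokl. Akad. Nauk SSSR 119 (1958), 1103--1105.

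\bibitem[Mil]{Mil} C. F. Miller III, On group-theoretic decision problems and their classification, Ann. of Math. Studies 68, Princeton, 1971.

\bibitem[Miln]{Miln} J. Milnor, On the existence of a connection with curvature zero, Comment. Math. Helv. 32 (1958), 215--223.

\bibitem[PT]{PT} V. P. Platonov and O. I. Tavgen, Grothendieck's problem on profinite completions and representations of groups, K-Theory 4 (1990), 89--101.

\bibitem[S]{S} Z. Sela, The isomorphism problem for hyperbolic groups I, Ann. of Math. 141 (1995), 217--283.

\bibitem[T]{T} M. Tancer, Simpler algorithmically unrecognizable 4-manifolds, arXiv:2310.07421.

\bibitem[W]{W} J. W. Wood, Bundles with totally disconnected structure group, Comment. Math. Helv. 46 (1971), 257--273.

\bibitem[Z]{Z} B. Zimmermann, Zur Klassifikation h\"oherdimensionaler Seifertscher Faserr\"aume, in: Low-dimensional topology, London Math. Soc. Lecture Note Ser. 95, Cambridge, 1985.

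\end{thebibliography}

\end{document}
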